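# The slice-ribbon conjecture for Montesinos links with more than one component

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Montesinos links with at least two components are slice. Such a link is topologically slice if and only if it is ribbon. This happens exactly when it has two components and its rational tangles cancel in nested pairs. As a consequence, the two-bridge knots, suitably directed, freely generate a free subgroup of the equivariant concordance group. This proves a conjecture of Alfieri and Boyle.

## 1. Introduction

A link in $S^3$ is *smoothly* (or *topologically*) *slice* if its components bound disjoint smooth (or locally flat) discs in $B^4$. It is *ribbon* if there are smooth discs without local maxima. The slice-ribbon conjecture for links asserts that smoothly slice links are ribbon.

Let $T_r$ be the rational tangle with fraction $r\in\mathbb Q$. The Montesinos link $M(r_1,\dots,r_n)$ is the numerator closure of $T_{r_1}+\dots+T_{r_n}$. We write $\alpha_i\ge1$ for the denominator of $r_i$. The pretzel link $P(p_1,\dots,p_n)$ is $M(1/p_1,\dots,1/p_n)$.

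The link is unchanged if we permute the entries cyclically, insert or delete a $0$, or add integers with total $0$ to the entries. If exactly $k\geq1$ denominators are even, it has $k$ components. If none is even, it has at most two. See [BZ, Chapter 12].

### Previous results

* Aceto [A] proved that a Seifert space over $S^2$ bounds a smooth rational homology $S^1\times B^3$ if and only if its Euler number is zero and its invariants occur in complementary pairs. Hence a smoothly slice Montesinos link with several components has a ribbon mutant. This leaves open which *orders* of the tangles give slice links, since the double branched cover does not depend on the order.
* Aceto, Kim, Park and Ray [AKPR] settled this smoothly for two-component pretzel links with four strands. They explain why their method is difficult to apply to more strands. Theirs is the positive result for links recorded in the recent paper [DHJM].
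* In the topological category, some four-strand cases follow from [HKL] and [Mi].

### New results

Let $\mathbb G$ be the group with generators $[r]$, for $r\in\mathbb Q/\mathbb Z$, and relations $[0]=1$ and $[r][-r]=1$. It is the free product of $\langle[1/2]\rangle=\mathbb Z/2$ and the free group on the $[r]$ with $0<r<1/2$.

**Theorem A.** *Let $L=M(r_1,\dots,r_n)$ have at least two components. The following are equivalent.*

1. *$L$ is topologically slice.*
2. *$L$ is ribbon.*
3. *$L$ has exactly two components, $\sum r_i=0$, and $[r_1]\cdots[r_n]=1$ in $\mathbb G$.*

For example, consider a pretzel link with at least two components and all $|p_i|\ge2$. It is slice if and only if at most two $p_i$ are even and the sequence can be emptied by repeatedly deleting adjacent pairs $p,-p$. Montesinos knots are not covered by the theorem.

Our second result concerns Sakuma's equivariant concordance group $\widetilde{\mathcal C}$ of directed strongly invertible knots. Alfieri and Boyle [AB] conjectured that it contains a nonabelian free group. Di Prisa [D] proved that it is not abelian. Di Prisa and Framba proved that every two-bridge knot has infinite order in it [DF1], and that it is not solvable [DF2].

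Let $r$ have odd denominator, and position $T_r$ so that it is invariant under rotation by $\pi$ about the horizontal axis. Let $K_r$ be its denominator closure, directed by the half-axis outside the tangle ball, oriented in the same way for all $r$. Up to mirror image, every two-bridge knot is a $K_r$ with $0<r<1/2$.

**Theorem B.**

1. *The knots $K_r$, for $0<r<1/2$ with odd denominator, freely generate a free subgroup of $\widetilde{\mathcal C}$. In particular, the trefoil $K_{1/3}$ and the figure-eight knot $K_{2/5}$ generate a free group of rank two.*
2. *The tangles $T_r$, for $0<r<1$ with odd denominator and even numerator, freely generate a free subgroup of the smooth or topological concordance group of 2-string links.*

The bare existence of a free subgroup can also be extracted from the argument of [DF2], which rests on Brown's theorem on mixed Tate motives, although it is not stated there. Theorem B gives explicit generators and does not use Brown's theorem.

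### Method

The starting point is the idea behind the moth polynomial of [DF1]. One builds an auxiliary curve from the given data and takes its Kojima–Yamasaki $\eta$-function [KY]. This function records how a lift of the curve links its translates in an infinite cyclic cover with torsion homology.

We apply this idea to a component of the branch set in the double branched cover of $L$. Linking numbers are additive over the tangles, so they cannot detect the order. We therefore keep the whole word in the meridians of the translates, rather than its abelianization. Each tangle then contributes an automorphism of a free group, and we prove that these automorphisms satisfy only the obvious relations.

Section 4 is a variant of Stallings' argument [S]. Lifting links to thickened fibre surfaces appears in [CM], Milnor invariants in thickened surfaces in [C], and Milnor invariants of covering links in [KWY]. The deduction of Theorem B from Theorem A follows [D].

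## 2. The ribbon discs

We prove (3)$\Rightarrow$(2), using a standard band move.

We claim that if $\sum r_i=0$ and $[r_1]\cdots[r_n]=1$, then some number $b$ of band moves turns $L$ into the unlink with $b+2$ components. We use induction on $n$. If $n\le2$, then $L$ is $M(0)$ or $M(r,-r)$. This is a two-bridge link of determinant zero, so it is the two-component unlink.

Let $n\ge3$. An integer entry can be absorbed into another entry. If there is none, two adjacent entries have integer sum, and we can move that integer to a third entry. We now have a subtangle $T_r+T_{-r}$.

A band joining its two upper ends produces the connected sum of $M(r,-r)$ with the Montesinos link of the remaining entries. This is the latter link together with a split unknot, and the claim follows.

Thus $L$ bounds a ribbon surface of Euler characteristic $2$ with no closed components. Since $L$ has two components, the surface consists of two discs.

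The implication (2)$\Rightarrow$(1) is immediate. Sections 3–7 prove (1)$\Rightarrow$(3).

## 3. The double branched cover

In Sections 3–5, $L=M(r_1,\dots,r_n)$ is topologically slice with $\ell\ge2$ components. By inserting zeros we may assume $n\ge3$. Let $W$ be the double cover of $B^4$ branched along slice discs, which have normal bundles [FQ, §9.3]. Put $Y=\partial W$.

**Lemma 3.1.** *We have $\ell=2$ and $\sum r_i=0$. Moreover, $W$ is a rational homology circle, and $H_1(Y;\mathbb Q)\to H_1(W;\mathbb Q)$ is an isomorphism.*

*Proof.* This is standard; compare [AKPR, §2]. The disc exterior has the homology of a wedge of $\ell$ meridians. By the mod 2 transfer sequence, its double cover has the rational homology of the corresponding graph, whose first Betti number is $2\ell-1$. Filling in the discs kills $\ell$ independent classes. So $b_1(W)=\ell-1$ and $b_2(W)=b_3(W)=0$. Duality gives $H_1(Y;\mathbb Q)\cong H_1(W;\mathbb Q)$.

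The manifold $Y$ is Seifert fibred over $S^2$ with Euler number $\pm\sum r_i$. Hence $b_1(Y)\le1$, with equality only if $\sum r_i=0$. ∎

Let $\widetilde W$ be the infinite cyclic cover associated with $H_1(W)/\text{torsion}$. We use the following results of Milnor [M].

* **(M1)** $H_*(\widetilde W;\mathbb Q)$ is finite-dimensional.
* **(M2)** $\varinjlim_V H^*(\widetilde W,V;\mathbb Q)=0$, where $V$ runs over the neighbourhoods of either one of the two ends.
* **(M3)** $(\widetilde W,\partial\widetilde W)$ satisfies rational Poincaré duality in dimension three.

Their proofs use only Poincaré duality and the fact that $W$ has the homotopy type of a finite complex. They therefore apply to topological $W$.

### A model for the cover

Let $N=\operatorname{lcm}(\alpha_i)$, $\Lambda=\frac1N\mathbb Z$ and $h_i=r_1+\dots+r_i$. Thus $h_0=h_n=0$. For $h\in\Lambda$ define maps of $\mathbb R$ by
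$$\tau_h(z)=z+h,\qquad \sigma_h(z)=h-z .$$
They form a group $\widetilde{\mathbb D}$, and $\mathbb D=\widetilde{\mathbb D}/\langle\tau_1\rangle$ is dihedral of order $2N$.

Let $Q$ be a polygon with corners $q_i$ and edges $e_i=[q_i,q_{i+1}]$, with indices modulo $n$. Set
$$F=(\mathbb D\times Q)/\!\sim,\qquad (g,x)\sim(g\sigma_{h_i},x)\quad\text{for }x\in e_i.$$
This is a closed connected orientable surface with an action of $\mathbb D$. The $\sigma_h$ reverse its orientation. We call the points over the corners *vertices*.

Since $\sigma_{h_i}\sigma_{h_{i-1}}=\tau_{r_i}$, we can orient $F$ so that the following holds.

> There are $N/\alpha_i$ vertices over $q_i$. The stabilizer of each in $\Lambda/\mathbb Z$ is generated by $\tau_{r_i}$, which acts there as rotation by $+2\pi/\alpha_i$. All other points have trivial stabilizer in $\Lambda/\mathbb Z$.

Let $\widetilde{\mathbb D}$ act diagonally on $F\times\mathbb R$. The quotient is obtained from $Q\times\mathbb R/\mathbb Z$ by folding the circles over $e_i$ by $z\mapsto h_i-z$. This is Montesinos' description of $(S^3,L)$, up to mirror image.

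Indeed, the two branch points on a circle over $e_i$ lie at $h_i/2+\frac12\mathbb Z$. On passing $q_i$ they move by $r_i$ half-turns relative to the meridian discs $z=\text{const}$. This gives the tangle $T_{\pm r_i}$, with a sign independent of $i$.

Consequently $Y=(F\times\mathbb R)/\Lambda$, and the preimage of $L$ in $F\times\mathbb R$ is
$$\bigcup_{h\in\Lambda}\operatorname{Fix}(\sigma_h|_F)\times\{h/2\}.$$
By Lemma 3.1, $\partial\widetilde W$ consists of a finite number $c\ge1$ of copies of $F\times\mathbb R$.

Write $N=2^\kappa m$ with $m$ odd. There are two cases.

* In the **odd case**, all $\alpha_i$ are odd.
* In the **even case**, exactly two are even. After a cyclic permutation, they are $\alpha_a$ and $\alpha_n$. Since $\sum r_i=0$, both have 2-part $2^\kappa$.

**Lemma 3.2.** *In the even case, $r_a+r_n\in\mathbb Z$.*

*Proof.* By (M3), the kernel of
$$H_1(F;\mathbb Q)^c=H_1(\partial\widetilde W;\mathbb Q)\longrightarrow H_1(\widetilde W;\mathbb Q)$$
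is Lagrangian. It is invariant under deck transformations, hence under the diagonal action of $\Lambda/\mathbb Z$. So all equivariant signatures of this action on $F$ vanish. The $G$-signature theorem [AS] then gives
$$\sum_x\cot(\theta_x/2)=0$$
for each nontrivial element, where $x$ runs over its fixed points and $\theta_x$ is its rotation angle at $x$.

By symmetry, assume $\alpha_a\ge\alpha_n$. If $\alpha_a=2$, the lemma is clear. Otherwise apply the formula to $\tau_{r_a}$. This element has even order, so its fixed points lie over $q_a$ or $q_n$.

The points over $q_a$ contribute $(N/\alpha_a)\cot(\pi/\alpha_a)\ne0$. So $\tau_{r_a}$ also fixes the points over $q_n$, which forces $\alpha_n=\alpha_a$. It has the same rotation angle at all of them, and the formula shows that this angle is $-2\pi/\alpha_n$. Hence $r_a\equiv-r_n \pmod 1$. ∎

Let $C=\frac1m\mathbb Z/\mathbb Z$. If a vertex has stabilizer of order $\alpha$ in $C$, its *label* is the element of that stabilizer which acts as rotation by $2\pi/\alpha$. A vertex over $q_i$ has label $r_i$ if $\alpha_i$ is odd, and $2^\kappa r_i$ if $\alpha_i$ is even.

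**Lemma 3.3.** *The set $\gamma=\operatorname{Fix}(\sigma_0|_F)$ is a circle. With a suitable orientation and starting point, the labels $\rho_1,\dots,\rho_q$ of its successive vertices are*
$$r_1,\dots,r_n$$
*in the odd case, and*
$$2^\kappa r_n,\ r_1,\dots,r_{a-1},\ 2^\kappa r_a,\ r_{a-1},\dots,r_1$$
*in the even case.*

*Proof.* The set $\gamma$ is a closed 1-manifold made of edges. The edges over $e_i$ are the $\tau_g(e_i)$ with $g\in\Lambda/\mathbb Z$. Such an edge lies in $\gamma$ exactly when $h_i+2g\equiv0 \pmod 1$.

In the odd case there is one solution for every $i$. So $\gamma$ projects homeomorphically onto $\partial Q$.

In the even case there are two solutions for $0\le i<a$, and none for $a\le i<n$. The $2\alpha_i$ edges at a vertex over $q_i$ alternately cover $e_{i-1}$ and $e_i$, and $\gamma$ uses an opposite pair. So its projection continues through odd corners and turns back at even ones. Thus $\gamma$ runs once from $q_n$ to $q_a$ and back. ∎

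## 4. A nonabelian version of the η-function

Fix one component $F\times\mathbb R$ of $\partial\widetilde W$. Put
$$\gamma_j=\tau_{j/m}(\gamma),\qquad J_j=\gamma_j\times\{j/m\}.$$
The $J_j$ are distinct lifts of a component of the branch set in $Y$. They therefore bound disjoint discs $\Delta_j\subset\widetilde W$, which are lifts of a branch disc.

For an integer $D\ge0$, remove $J_1,\dots,J_D$ from $F\times\mathbb R$, and attach a cone on $F\times[T,\infty)$ for large $T$. Let $\Gamma_D$ be the fundamental group of the resulting space, based at the cone point. It is independent of $T$ and is generated by conjugates of the meridians of $J_1,\dots,J_D$.

**Proposition 4.1.** *Every homomorphism from $\Gamma_D$ to a finitely generated torsion-free nilpotent group kills the conjugacy class of $J_0$.*

*Proof.* Put $E=\widetilde W\setminus(\Delta_1\cup\dots\cup\Delta_D)$. Consider the end of $\widetilde W$ to which $F\times\{T\}$ tends as $T\to+\infty$. Let $V$ run over its neighbourhoods that miss the discs.

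By the Thom isomorphism, $H^*(\widetilde W,E;\mathbb Q)$ is $\mathbb Q^D$, concentrated in degree two. The exact sequence of the triple $(\widetilde W,E,V)$ and (M2) give
$$\varinjlim H^2(E,V;\mathbb Q)=0,\qquad \varinjlim H^1(E,V;\mathbb Q)\cong\mathbb Q^D. \tag{4.1}$$
The second isomorphism is evaluation on the meridians.

Let $\pi_V=\pi_1(E\cup\operatorname{cone}V)$, based at the cone point. There are compatible maps $\Gamma_D\to\pi_{V'}\to\pi_V$ for $V'\subset V$. Moreover, naturally in $V$,
$$H^1(\pi_V;\mathbb Q)=H^1(E,V;\mathbb Q),\qquad H^2(\pi_V;\mathbb Q)\subset H^2(E,V;\mathbb Q).$$

Embed the target group in its rational Malcev completion $G$. We show, by induction on $\dim G$, that every homomorphism $f:\Gamma_D\to G$ factors through some $\pi_V$.

Choose a central subgroup $\mathbb Q\subset G$. By induction, the map to $G/\mathbb Q$ factors through some $\pi_V$. The obstruction to lifting $\pi_V\to G/\mathbb Q$ to $G$ lies in $H^2(\pi_V;\mathbb Q)$. By (4.1), it vanishes after we shrink $V$.

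On $\Gamma_D$, a lift differs from $f$ by a homomorphism $\Gamma_D\to\mathbb Q$. This homomorphism is determined by its values on the meridians. By (4.1), it extends to $\pi_V$ after we shrink $V$ again. Correcting the lift by this extension completes the induction.

Finally, $J_0$ is trivial in every $\pi_V$, because it bounds $\Delta_0\subset E$. ∎

## 5. Computing the obstruction

Let $\mathbb F_D$ be the free group on $y_0,\dots,y_D$, with the convention that $y_j=1$ for $j>D$. For $r\in C$ of order $\alpha$, put
$$P_r=\{d\ge1:\ d/m\equiv lr \ (\mathrm{mod}\ 1)\text{ for some integer }0<l<\alpha/2\}.$$
List its elements as $d_1<d_2<\cdots$. Define
$$\psi_r(y_j)=g_jy_jg_j^{-1},\qquad g_j=\cdots y_{j+d_3}\,y_{j+d_2}\,y_{j+d_1}.$$
Each generator is conjugated by a word in later generators, so $\psi_r$ is an automorphism of $\mathbb F_D$. Set
$$\phi_r=\psi_{-r}^{-1}\circ\psi_r .$$
Then $\phi_0=1$ and $\phi_{-r}=\phi_r^{-1}$.

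**Proposition 5.1.** *Let $\rho_1,\dots,\rho_q$ be the labels in Lemma 3.3. Then $\Phi=\phi_{\rho_1}\circ\dots\circ\phi_{\rho_q}$ is the identity of $\mathbb F_D$ for every $D$.*

*Proof.* **The diagram.** Parametrize $\gamma$, starting just before its first vertex. Transport the parametrization to $\gamma_j=\operatorname{Fix}(\sigma_{2j/m})$ by $\tau_{j/m}$.

A point of $\gamma_j\cap\gamma_{j+d}$ is fixed by $\tau_{2d/m}$, hence by $\tau_{d/m}$ because $m$ is odd. It therefore has the same parameter on both curves. If $m\mid d$, the two parametrized curves coincide. Otherwise they meet only at vertices.

Consider a vertex of $\gamma_j$ with label $r$ of order $\alpha$. The curve $\gamma_{j+d}$ passes through it exactly when $d/m\equiv lr$ for some $l$. Its direction there is that of $\gamma_j$, rotated by $2\pi l/\alpha$.

Move each $J_j$, for $0\le j\le D$, within its level by a small generic distance $\varepsilon_j$ to its left, where $\varepsilon_0>\dots>\varepsilon_D>0$. We obtain a link diagram on $F$ whose crossings all lie near vertices. At each crossing, the curve with the larger index is on top.

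The group $\Gamma_D$ has the Wirtinger presentation of the diagram of $J_1,\dots,J_D$, with meridians joined vertically to the cone point. This follows from the usual van Kampen argument [KK].

Cut all $D+1$ curves at the starting parameter. The Wirtinger group of the cut diagram is free on the initial meridians $y_0,\dots,y_D$. The terminal meridian of $J_j$ is $\lambda_j^{-1}y_j\lambda_j$, where $\lambda_j\in\langle y_{j+1},\dots,y_D\rangle$ is the word read along $J_j$. Thus
$$\Gamma_D=\langle y_1,\dots,y_D\mid \lambda_j^{-1}y_j\lambda_j=y_j,\ 1\le j\le D\rangle, \tag{5.1}$$
and $J_0$ represents $\lambda_0$. We next show that
$$\lambda_j^{-1}y_j\lambda_j=\Phi(y_j). \tag{5.2}$$

**One vertex.** Over a small disc around a vertex with label $r$, the strands are oriented horizontal chords at different heights. Each chord divides its level into a left side and a right side.

The fundamental group of their complement is free on loops $z_j$, one for each chord. The loop $z_j$ passes every higher chord on the left. It goes down on the right of chord $j$ and comes up on its left.

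Consider a path from the top to just above chord $j$ that passes certain chords on the right and the others on the left. It equals the product of the corresponding $z$'s, highest first, followed by the path that stays on the left.

The exit point of chord $j$ lies to the right of chord $j+d$ exactly when $\sin(2\pi l/\alpha)>0$, that is, when $d\in P_r$. The entry point lies to the right exactly when $d\in P_{-r}$. This includes parallel chords: there both points lie on the left, because $\varepsilon_j>\varepsilon_{j+d}$.

Hence the exit meridian of chord $j$ is the word $\psi_r(y_j)$ evaluated on the $z$'s. Its entry meridian is $\psi_{-r}(y_j)$ evaluated on the $z$'s.

**Composition.** Let $\iota_i$ send $y_j$ to the meridian of $J_j$ after its $i$-th vertex, with $\iota_0$ the identity. Let $\theta_i$ send $y_j$ to the loop $z_j$ at that vertex. We have shown that
$$\iota_{i-1}=\theta_i\circ\psi_{-\rho_i},\qquad \iota_i=\theta_i\circ\psi_{\rho_i}.$$
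So $\iota_i=\iota_{i-1}\circ\phi_{\rho_i}$, which proves (5.2).

**Induction on $D$.** The case $D=0$ is trivial. Suppose $\Phi$ is the identity on $\mathbb F_{D-1}$. Its definition is invariant under shifting indices, so it fixes $y_1,\dots,y_D$ in $\mathbb F_D$.

By (5.1) and (5.2), $\Gamma_D$ is then free on $y_1,\dots,y_D$. Free groups are residually torsion-free nilpotent, so Proposition 4.1 gives $\lambda_0=1$. Hence $\Phi$ also fixes $y_0$. ∎

## 6. The automorphisms generate a free group

This section is purely algebraic. Fix an odd integer $m\geq3$. Let $H\subset\prod_D\operatorname{Aut}(\mathbb F_D)$ be the group generated by the $\phi_r$ with $r\in C$.

**Theorem 6.1.** *The group $H$ is free on $\phi_{1/m},\phi_{2/m},\dots,\phi_{(m-1)/(2m)}$.*

We embed $H$ in a free pro-unipotent group. There it suffices to find enough continuous homomorphisms from $H$ to $\mathbb Z$, which we obtain from a Burau-type representation.

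We use two classical results.

* **Magnus** [MKS, Chapter 5]. The exponentials of the generators of a completed free Lie algebra over $\mathbb Q$ freely generate a free group. The filtration by bracket length induces its lower central series.
* **Shirshov–Witt** [R, Chapter 2]. Every subalgebra of a free Lie algebra over a field is free. For a positive grading, a graded subalgebra is free on homogeneous elements.

### 6.1. A freeness criterion

Let $\mathfrak f$ be the free Lie algebra over $\mathbb Q$ on $X_0,X_1,\dots$, completed with respect to the weights $\operatorname{wt}X_j=j+1$. Let $\mathfrak f_+$ be the closed subalgebra generated by $X_1,X_2,\dots$. The shift $S:X_j\mapsto X_{j+1}$ strictly raises weight.

For $f\in\mathfrak f_+$, define a continuous derivation by
$$\partial_f(X_j)=[S^jf,X_j].$$
It commutes with $S$, preserves $\mathfrak f_+$, and determines $f$. The Jacobi identity gives
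$$[\partial_f,\partial_g]=\partial_{\{f,g\}},\qquad \{f,g\}=[g,f]+\partial_fg-\partial_gf .$$
This is a form of Ihara's bracket. So the $\partial_f$ form a Lie algebra $\mathfrak u$. Let $\mathfrak u_w$ consist of the $\partial_f$ for which all terms of $f$ have weight at least $w$.

For homogeneous $f,g\in\mathfrak f_+$, only shifts $S^j$ with $j\ge1$ occur in $\partial_fg$ and $\partial_gf$. Their terms therefore have weight strictly greater than $\operatorname{wt}f+\operatorname{wt}g$. So the bracket on the associated graded algebra $\operatorname{gr}\mathfrak u$ is $(f,g)\mapsto[g,f]$. Thus **$\operatorname{gr}\mathfrak u$ is a free Lie algebra**, and each of its graded pieces is finite-dimensional.

Put $U=\exp\mathfrak u$ and $U_w=\exp\mathfrak u_w$. Since $\operatorname{ad}f-\partial_f$ kills $X_0$, the Baker–Campbell–Hausdorff formula gives
$$e^{\partial_f}X_0=e^{\partial_f}e^{\operatorname{ad}f-\partial_f}X_0=e^{\operatorname{ad}f'}X_0,\qquad f'=f+\tfrac12\partial_ff+\cdots\in\mathfrak f_+.$$
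Each homogeneous part of $f'-f$ depends only on parts of $f$ of lower weight. So $f\mapsto f'$ is a bijection of $\mathfrak f_+$. Hence $U$ consists of all automorphisms $X_j\mapsto e^{\operatorname{ad}S^jf'}X_j$ with $f'\in\mathfrak f_+$.

Put $y_j=e^{X_j}$. The infinite products $g_j$ of Section 5 converge, so $\psi_r\in U$. Setting $X_j=0$ for $j>D$ recovers the action on $\mathbb F_D$, and these truncations together determine an element of $U$. We may therefore regard $H$ as a subgroup of $U$.

**Lemma 6.2.** *Let $A\subset U$ be generated by $k$ elements. If $A/(A\cap U_w)$ has first Betti number $k$ for some $w$, then $A$ is free on these elements.*

*Proof.* Let $\xi_1,\dots,\xi_k$ be the logarithms of the generators, and let $\mathfrak a$ be the closed Lie subalgebra they generate. By Shirshov–Witt, $\operatorname{gr}\mathfrak a\subset\operatorname{gr}\mathfrak u$ is free on homogeneous elements, with finitely many of each weight.

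Lift these elements to $\mathfrak a$. The map from the weight-completed free Lie algebra on the lifts to $\mathfrak a$ is an isomorphism, because it is one on associated graded algebras.

The quotient $\mathfrak a/(\mathfrak a\cap\mathfrak u_w)$ is the rational Malcev Lie algebra of $A/(A\cap U_w)$. Its abelianization therefore has dimension $k$. So the $\xi_i$ form a basis of $\mathfrak a/\overline{[\mathfrak a,\mathfrak a]}$.

It follows that $\mathfrak a$ is a completed free Lie algebra of rank $k$, and that the $\xi_i$ are free generators. Magnus' theorem finishes the proof. ∎

### 6.2. A Burau-type representation

Let $R=\mathbb Q[[\hbar]]$ and $s=e^\hbar$. A series $p=\sum p_kx^k\in R[[x]]$ defines an affine action of $\mathbb F_D$ on $R$, in which $y_{D-k}$ acts as the dilation
$$z\longmapsto p_k+s^{-1}(z-p_k).$$

Let $\phi$ be a product of the $\psi_r^{\pm1}$. Then $\phi(y_{D-k})$ acts as a dilation with the same ratio. Its centre $p'_k$ is an $R$-linear function of $p_0,\dots,p_k$, is congruent to $p_k$ modulo $\hbar$, and is independent of $D\ge k$. Define
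$$B(\phi)p=\sum p_k'x^k .$$
Then $B(\phi\circ\phi')=B(\phi')B(\phi)$.

Let $\nu_r(k)$ be the number of $d\in P_r$ with $d\le k$. For $\psi_r$, the centre $p_k'$ is the image of $p_k$ under $g_{D-k}$, namely
$$p'_k=s^{-\nu_r(k)}\Big(p_k+(s-1)\sum_{i=1}^{\nu_r(k)}s^{i-1}p_{k-d_i}\Big).$$
Thus $B(\psi_r)=G_r^{-1}A_r$, where $G_rx^k=s^{\nu_r(k)}x^k$ and $A_r$ is multiplication by $1+(s-1)\sum_{i\ge1}s^{i-1}x^{d_i}$.

Let $r\neq0$ have order $\alpha$, and put $\mu=(\alpha-1)/2$. Both $P_r$ and $P_{-r}$ are periodic modulo $m$, with $\mu$ elements per period. Put $\Sigma x^k=s^{\mu k/m}x^k$. Then $G_{\pm r}=\Sigma\,\Pi_{\pm r}$, where $\Pi_{\pm r}$ multiplies $x^k$ by a rational power of $s$ that depends only on $k \bmod m$.

Since $d_{i+\mu}=d_i+m$, the operator $\Sigma^{-1}A_r\Sigma$ is multiplication by
$$a_r=1+\frac{s-1}{1-x^m}\sum_{i=1}^{\mu}s^{\,i-1-\mu d_i/m}\,x^{d_i}.$$
Consequently
$$B(\phi_r)=G_r^{-1}A_rA_{-r}^{-1}G_{-r}=\Pi_r^{-1}\circ\frac{a_r}{a_{-r}}\circ\Pi_{-r}. \tag{6.1}$$

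**Lemma 6.3.** *There is a homomorphism $\chi$ from $H$ onto a free abelian group of rank $(m-1)/2$ that kills every $\phi$ with $B(\phi)\equiv1 \pmod{\hbar^m}$.*

*Proof.* Put
$$t=x^m,\qquad u=\frac{\hbar}{1-t},\qquad \mathcal O=\mathbb Q[x][[u]]\subset\mathbb Q[[x,u]]=R[[x]].$$
The ring $\mathcal O$ is free over $\mathbb Q[t][[u]]$ with basis $1,x,\dots,x^{m-1}$.

Every rational power of $s=e^{(1-t)u}$ lies in $\mathbb Q[t][[u]]$ and is congruent to $1$ modulo $1-t$. So the $\Pi_r^{\pm1}$ preserve $\mathcal O$ and induce the identity modulo $1-t$. Also, $(s-1)/(1-t)$ lies in $u\,\mathbb Q[t][[u]]$ and is congruent to $u$ modulo $1-t$. So $a_r$ is a unit of $\mathcal O$.

Let $\operatorname{ev}:\mathcal O\to\mathbb C[[u]]$ be the substitution $x=e^{4\pi \mathrm i/m}$. It kills $1-t$. With $\zeta=e^{2\pi \mathrm ir}$, we obtain
$$\operatorname{ev}(a_r)=1+c_ru,\qquad c_r=\sum_{l=1}^{\mu}\zeta^{2l}=-\frac{\zeta}{1+\zeta}.$$
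By (6.1), for all $p\in\mathcal O$,
$$\operatorname{ev}(B(\phi_r)p)=\frac{1+c_ru}{1+c_{-r}u}\,\operatorname{ev}(p).$$
Hence $\chi(\phi)=\operatorname{ev}(B(\phi)1) \bmod u^m$ defines a homomorphism $H\to(\mathbb C[u]/u^m)^\times$.

If $B(\phi)\equiv1\pmod{\hbar^m}$, then $B(\phi)1-1$ lies in $\mathcal O\cap u^m\mathbb Q[[x,u]]=u^m\mathcal O$. So $\chi(\phi)=1$.

The $m-1$ numbers $c_r$ with $r\ne0$ are distinct and nonzero. By the Vandermonde determinant, the polynomials
$$\log(1+c_ru)\equiv\sum_{j=1}^{m-1}(-1)^{j-1}\frac{c_r^{\,j}}{j}u^j \pmod{u^m}$$
are linearly independent. So the elements $\chi(\phi_r)$ with $0<r<1/2$ are multiplicatively independent. ∎

### 6.3. Proof of Theorem 6.1

By Lemmas 6.2 and 6.3, it suffices to find $w$ such that $B(\phi)\equiv1\pmod{\hbar^m}$ for all $\phi\in H\cap U_w$.

The operators $B(\phi_r)-1$ are divisible by $\hbar$. So modulo $\hbar^m$, any product of $m$ of them vanishes. The unital $\mathbb Q$-algebra they generate modulo $\hbar^m$ is therefore finite-dimensional, and it contains the image of $H$.

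The kernels of its actions on $R[[x]]/(\hbar^m,x^{D+1})$ decrease with $D$ and have zero intersection. So we can fix $D$ such that this action is faithful.

Let $w=(m+1)(D+1)$ and $\phi\in H\cap U_w$. A bracket in $X_0,\dots,X_D$ of weight at least $w$ has length at least $m+1$. Hence $\phi(y_j)y_j^{-1}$ lies in the $(m+1)$-st lower central subgroup of $\mathbb F_D$.

In our affine actions, $\mathbb F_D$ acts by matrices congruent to the identity modulo $\hbar$. So this subgroup acts trivially modulo $\hbar^{m+1}$. Comparing the constant terms of the actions of $\phi(y_{D-k})$ and $y_{D-k}$ gives
$$(1-s^{-1})p'_k\equiv(1-s^{-1})p_k \pmod{\hbar^{m+1}}.$$
Thus $p'_k\equiv p_k\pmod{\hbar^m}$ for all $k\le D$. By the choice of $D$, we get $B(\phi)\equiv1\pmod{\hbar^m}$. ∎

## 7. Proofs of the main theorems

### Theorem A, (1)$\Rightarrow$(3)

By Lemma 3.1, $L$ has two components and $\sum r_i=0$. Proposition 5.1 and Theorem 6.1 give
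$$[\rho_1]\cdots[\rho_q]=1\quad\text{in }\mathbb G .$$
(If $m=1$, all labels are zero and this is trivial.) In the odd case, Lemma 3.3 shows that this is the required conclusion.

In the even case, put $\omega=[r_1]\cdots[r_{a-1}]$ and $g=[2^\kappa r_n]$. Both lie in the free subgroup $\mathbb G_0$ whose basis consists of the $[r]$ with $0<r<1/2$ and odd denominator. Let $\iota$ be the automorphism of $\mathbb G_0$ that inverts every basis element. By Lemmas 3.2 and 3.3, the relation reads
$$g\,\omega\,g^{-1}=\iota(\omega).$$

So $\omega$ commutes with the involution $\iota g$ in $\mathbb G_0\rtimes\langle\iota\rangle$. This group is a free product of groups of order two, generated by $\iota$ and by the $\iota[r]$ for basis elements $[r]$. In such a free product, the centralizer of an involution has order two. Since $\mathbb G_0$ is torsion-free, $\omega=1$.

Permuting the entries cyclically so as to exchange the roles of the two even entries gives $[r_{a+1}]\cdots[r_{n-1}]=1$ as well. Hence, by Lemma 3.2,
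$$[r_1]\cdots[r_n]=[r_a][r_n]=1. \qquad ∎$$

### Theorem B

(1) The inverse of $K_r$ in $\widetilde{\mathcal C}$ is its mirror image with the axis reversed. It is obtained by reflecting in a plane perpendicular to the axis, and is $K_{-r}$. The equivariant connected sum joins the knots along the closing arcs that meet the axis.

So a nonempty reduced word in the given knots is represented by the denominator closure of a sum $T_{r_1}+\dots+T_{r_n}$ with $[r_1]\cdots[r_n]\ne1$. It is directed by the outer half-axis.

Its butterfly link is obtained by a band move along that half-axis. It is therefore the two-component link $M(r_1,\dots,r_n,e)$ for some integer $e$. By Theorem A, this link is not slice. The butterfly link of an equivariantly slice knot is slice ([BI]; see also [DF1, §2]). So the word is nontrivial in $\widetilde{\mathcal C}$.

(2) The given tangles are 2-string links, and the concordance inverse of $T_r$ is $T_{-r}$. When $r$ has odd denominator, exactly one of $r$ and $1-r$ has even numerator. So the corresponding $[r]$ form a basis of $\mathbb G_0$.

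By Theorem A, the closure of a nonempty reduced word in these tangles is not topologically slice. The word is therefore not concordant to the trivial string link. ∎
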